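\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\renewcommand{\P}{\mathrm P}\newcommand{\E}{\mathrm E}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cT}{\mathcal T}
\newcommand{\hb}{\hat\beta}\newcommand{\sh}{\mathsf h}
\newcommand{\one}{\mathbf 1}\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
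\DeclareMathOperator{\sd}{sd}

\begin{document}

\title[The anisotropic KPZ equation]{The anisotropic KPZ equation\\ in the entire subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional KPZ equation with a general quadratic nonlinearity $\frac12\nabla h\cdot Q\nabla h$, driven by a regularized noise whose strength $\hb$ is attenuated logarithmically. Unless $Q$ is scalar or traceless, this critical equation has neither a Cole--Hopf transform nor a known invariant measure. For every symmetric $Q$, and whenever $\hb^2\det Q<1$, we show that the height converges to a Gaussian field with multi-scale correlations, and that it has Edwards--Wilkinson fluctuations with explicit renormalized coefficients. When $\hb^2\det Q\ge1$ the variance of the height is unbounded. Hence there is a phase transition if and only if $\det Q>0$. This proves, in the weak coupling limit, the dichotomy predicted by Wolf in 1991. The proof makes the one-loop renormalization flow rigorous, by homogenizing the diffusion that carries the response of the height to the noise.
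\end{abstract}

\maketitle

\section{Introduction}

A stochastic PDE is \emph{critical} when a change of scale leaves the strength of its nonlinearity unchanged. Power counting is then of no help, and one has to ask: \emph{Does the effective coupling grow with the scale, and at what point does the linear theory break down?} A basic example is the two-dimensional anisotropic KPZ equation
\begin{equation}\label{eq:akpz}
\partial_t h=\tfrac12\Delta h+\tfrac12\nabla h\cdot Q\nabla h+\beta\dot W,\qquad x\in\R^2,
\end{equation}
where $\dot W$ is space-time white noise and $Q$ is a symmetric matrix. It models a growing surface, and $Q$ is the Hessian of the growth speed as a function of the slope. From a one-loop computation, Wolf \cite{W91} predicted that the answer depends on the sign of $\det Q$. If $\det Q>0$, the nonlinearity is marginally relevant and drives the system to strong coupling. If $\det Q\le0$, it does not.

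Caravenna, Sun and Zygouras \cite{CSZ17} found a precise form of marginal relevance. Regularize the noise at scale $\eps$ and take $\beta=\hb\sqrt{2\pi/\log\eps^{-1}}$. For $Q=\Id$ they proved that the height has a Gaussian limit if $\hb<1$, and that this fails for $\hb\ge1$. They asked whether such a transition occurs more generally, in particular for nonlinear critical SPDEs.

For \eqref{eq:akpz}, two cases have been understood since then, each through an exact structure.
\begin{itemize}
\item For $Q=\Id$, the Cole--Hopf transform linearizes the equation. Edwards--Wilkinson fluctuations hold for all $\hb<1$ \cite{CSZ20}; see \cite{CD20,G20} for small $\hb$. The critical window is treated in \cite{CSZ23,B26}.
\item For $Q=\mathrm{diag}(1,-1)$, a suitable regularization leaves the Gaussian free field invariant. At stationarity, Cannizzaro, Erhard and Toninelli \cite{CET23a} proved Edwards--Wilkinson fluctuations for all $\hb$; see also \cite{CES21,CET23b}.
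\end{itemize}
We know of no limit theorem for \eqref{eq:akpz} when $Q$ is neither scalar nor traceless, even for small $\hb$. Among other critical equations, the semilinear heat equation can be analyzed through its martingale structure \cite{DG22}. For the four-dimensional Anderson model, the perturbation series was analyzed term by term in \cite{GR26}, and the solution itself was treated at small coupling in \cite{DS26}.

In this paper we treat every $Q$, in the entire subcritical regime.
\begin{itemize}
\item If $\hb^2\det Q<1$, the centered height converges pointwise to a Gaussian field with an explicit \emph{multi-scale covariance}.
\item In the same regime, its spatial averages converge to an \emph{Edwards--Wilkinson equation}, with an explicit anisotropic diffusivity and noise strength.
\item If $\hb^2\det Q\ge1$, the variance of the height is unbounded. The transition of \cite{CSZ17} thus occurs exactly when $\det Q>0$, at $\hb_c=(\det Q)^{-1/2}$.
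\end{itemize}
We do not describe the solution at or above $\hb_c$, and Wolf's prediction at fixed $\beta$ remains open.

The proof uses no perturbation series. Gaussian calculus was brought to the 2d KPZ equation in \cite{CD20,G20}, where it was applied to the Cole--Hopf solution. Here we apply it to a diffusion with drift $Q\nabla h$. Analyzing a diffusion in a random drift scale by scale goes back to \cite{BK91}; see \cite{ABK24,CMOW22} for a critical incompressible drift. We borrow exponential and BMO estimates from the theory of quadratic backward SDEs \cite{BH06,K94}. Our comparison of a rare environment with a nearby typical one follows an argument of Talagrand, used for polymers in \cite{CH02}.

\section{The model and our results}

\subsection{The model}
Fix a real symmetric $2\times2$ matrix $Q$ with eigenvalues $q_1,q_2$, an even probability density $j\in C_c^\infty(\R^2)$, and $\kappa\ge1$. For $N\in\mathbb N$, let $L$ be an integer with $N\le L\le N^\kappa$. Let $\xi_0,\xi_1,\dots$ be independent white noises on the torus $\T=\R^2/L\mathbb Z^2$. We study
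\begin{equation}\label{eq:model}
\partial_t\sh=\tfrac12\Delta\sh+\tfrac12\nabla\sh\cdot Q\nabla\sh+\beta\sum_{k\ge0}\delta(t-k)\,(j*\xi_k)(x),\qquad \sh(0,\cdot)=0 .
\end{equation}
This means that on $(k,k+1]$, $\sh$ solves the deterministic equation with initial datum $\sh(k,\cdot)+\beta j*\xi_k$. The maximum principle for $\nabla\sh$ gives a unique global smooth solution. We take $\beta=\beta_N$ with
\begin{equation}
\beta^2\log N\longrightarrow 4\pi\hb^2,\qquad \hb\in(0,\infty).
\end{equation}
With $\eps=N^{-1/2}$, the field $\sh(Nt,\sqrt Nx)$ solves \eqref{eq:akpz} with the noise mollified at scale $\eps$ in space and discretized at scale $\eps^2$ in time. The torus is an infrared cutoff, whose size diverges in these units.

\subsection{Results}
Put $\mathsf d=\hb^2\det Q$ and $\mathsf a=\frac14\hb^2(q_1-q_2)^2$. For $\mathsf d<1$ and $u\in[0,1]$, define
\begin{equation}\label{eq:explicit}
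\begin{gathered}
\nu(u)=\Id+\frac{\hb^2u}{2(1+\sqrt{1-\mathsf du})}\big(Q^2-(\det Q)\Id\big),\\
D(u)=\frac{(1+\mathsf au)^{3/2}}{1-\mathsf du},\qquad
\gamma(u)=\hb^2\,\frac{1+\mathsf au}{1-\mathsf du}.
\end{gathered}
\end{equation}
One has $\det\nu(u)=1+\mathsf au$, so by continuity $\nu(u)$ is positive definite.

\begin{theorem}[Multi-scale Gaussian limit]\label{th:point}
Assume $\hb^2\det Q<1$. Consider finitely many points $(t^{(i)}_N,x^{(i)}_N)$, with integer times $N^{1-o(1)}\le t_N^{(i)}\le N$, such that
\[
1\vee|t^{(i)}_N-t^{(l)}_N|\vee|x^{(i)}_N-x^{(l)}_N|^2=N^{\zeta_{il}+o(1)},\qquad \zeta_{il}\in[0,1],
\]
the distance being that of $\T$. Then the variables $(\sh-\EE\sh)(t^{(i)}_N,x^{(i)}_N)$ converge jointly in law to a centered Gaussian vector with covariances $\int_{\zeta_{il}}^1\gamma(u)\dd u$. The covariances also converge.
\end{theorem}

\begin{theorem}[Edwards--Wilkinson fluctuations]\label{th:field}
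Assume $\hb^2\det Q<1$. Jointly for finitely many $t\in(0,1]$ and $\phi\in C_c(\R^2)$,
\[
\frac1\beta\int\phi(x)\,(\sh-\EE\sh)\big(\lfloor Nt\rfloor,\sqrt Nx\big)\dd x\ \xrightarrow[N\to\infty]{d}\ \int\phi(x)\,\mathsf v(t,x)\dd x,
\]
where $\partial_t\mathsf v=\frac12\nabla\cdot\nu(1)\nabla\mathsf v+\sqrt{D(1)}\,\dot W$ on $\R^2$ and $\mathsf v(0,\cdot)=0$.
\end{theorem}

\begin{corollary}[Phase transition]\label{cor}
As $N\to\infty$, $\max_{t\in\{1,\dots,N\}}\Var\sh(t,0)$ stays bounded if $\hb^2\det Q<1$, and tends to infinity if $\hb^2\det Q\ge1$.
\end{corollary}

\begin{remark}
For $Q=\Id$ we get $\nu(1)=\Id$, $D(1)=(1-\hb^2)^{-1}$ and covariances $\log\frac{1-\hb^2\zeta}{1-\hb^2}$. These are the values found in \cite{CSZ17,CSZ20}. For $Q=\mathrm{diag}(1,-1)$ we get $\nu(1)=D(1)\Id$ with $D(1)=(1+\hb^2)^{1/2}$. This is the effective diffusivity of \cite{CET23a}, where $\hb^2=2\hat\lambda^2/\pi$. Those papers use other regularizations.
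\end{remark}

\section{Heuristics}

On the time scale $N^u$, the solution should look like that of a linear equation with diffusivity $\nu(u)$ and noise variance $\beta^2D(u)$. The matrix $Q$ is not renormalized, because of Galilean invariance. Each doubling of the scale changes $\nu$ and $D$ by $O(\beta^2)$, and there are $O(\beta^{-2})$ doublings.

Choose axes in which $Q$ is diagonal. Write $\nu=\mathrm{diag}(\nu_1,\nu_2)$, $\lambda_i=q_i/\nu_i$ and $\gamma=\hb^2D/\sqrt{\nu_1\nu_2}$. Second order perturbation theory gives Wolf's flow
\begin{equation}\label{eq:wolf}
\frac{\dot\nu_i}{\nu_i}=\frac\gamma4\lambda_i(\lambda_i-\lambda_{3-i}),\qquad
\frac{\dot D}{D}=\gamma\Lambda,\qquad \Lambda=\frac{3\lambda_1^2+2\lambda_1\lambda_2+3\lambda_2^2}8,
\end{equation}
started from $\nu=\Id$ and $D=1$.

This flow can be solved exactly. For $x=\gamma\lambda_1\lambda_2$ and $y=\frac14\gamma(\lambda_1-\lambda_2)^2$, it gives
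\[
\dot x=x^2,\qquad\dot y=-y^2,\qquad \dot D/D=x+\tfrac32y,\qquad(\log\nu_1\nu_2)^{\displaystyle\cdot}=y .
\]
Moreover $\gamma(\lambda_1-\lambda_2)$ has logarithmic derivative $x/2$. Since $x(0)=\mathsf d$ and $y(0)=\mathsf a$, integration gives \eqref{eq:explicit}. The determinant appears because $x$ evolves autonomously and blows up at $u=1/\mathsf d$ when $\mathsf d>0$.

Our proof follows a finer quantity than $D$. It is the overlap $c(u,\theta)$ between the responses of two solutions whose noises have correlation $\theta\in[0,1]$. The function
\[
c(u,\theta)=\big(1-\theta(1-1/D(u))\big)^{-2}
\]
satisfies $c(0,\theta)=1$, $c(u,\theta)\le D(1)^2$, $\int_0^1c(u,\theta)\dd\theta=D(u)$, and
\begin{equation}\label{eq:cflow}
\partial_uc(u,\theta)=\frac{2\hb^2\Lambda}{\sqrt{\det\nu}}\;c(u,\theta)\int_0^\theta c(u,\vartheta)\dd\vartheta .
\end{equation}

There are two difficulties. First, each doubling must be computed up to $o(\beta^2)$. We extract the factor $\beta^2$ exactly by Gaussian integration by parts, after which qualitative homogenization is enough. Second, the noise is not uniformly small: it is of order one in regions of density $N^{-\mathrm{const}}$. We control these regions by Gaussian isoperimetry.

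\section{Proof steps}

From now on $\hb^2\det Q<1$, and $q=1\vee\|Q\|$.

\subsection{The response diffusion}
We reverse time. Put $h(t,x)=\sh(N-t,x)$, $\omega_k=\beta\xi_{N-k}$ and $V_k=j*\omega_k$ for $1\le k\le N$. Then $h(N)=0$ and $h(k-)=h(k)+V_k$. We call $\omega$ the \emph{environment} and $V_k$ the \emph{kicks}.

For $z=(s,x)$, let $\P^z$ be the law of the diffusion in $\R^2$ given by
\[
\mathrm dX_t=Q\nabla h(t,X_t)\dd t+\mathrm dW_t,\qquad X_s=x,
\]
with filtration $(\cF_t)$. Let $\P^z_t$ be the law of $X_t$. Let $\cH=\ell^2(\{1,\dots,N\};L^2(\T))$, with norm $\|\cdot\|$. For $f\in\cH$ put
\[
F_f=\sum_{k>s}(j*f_k)(X_k),\qquad u_f(z)=\E^zF_f=\langle\rho^z,f\rangle .
\]
Here $\rho^z_k$ is the density of $\P^z_k*j$ on $\T$ for $k>s$, and is zero for $k\le s$.

Every $G\in L^2(\P^z)$ can be written as $\E^zG+\int Z^G\cdot\mathrm dW$. We set
\[
[G,G']=\int Z^G\cdot QZ^{G'}\dd t,\qquad\text{so that}\qquad|\E^z[G,G']|\le q\sd(G)\sd(G'),
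\]
where $\sd$ is the standard deviation under $\P^z$. Let $\cD_f$ be the derivative in $\omega$ in the direction $f$, and $\cD$ the corresponding gradient. Linearizing the equation gives $\cD_fh=u_f$, so the drift varies by $Q\nabla u_f$. Since $Z^{F_f}=\nabla u_f(t,X_t)$, Girsanov's theorem gives
\begin{equation}\label{eq:calc}
\cD h(z)=\rho^z,\qquad \cD_f\,\E^zG=\E^z[G,F_f].
\end{equation}
For $G=g(X_t)$, the bracket $[G,G]$ is an additive functional, and one more differentiation gives
\begin{equation}\label{eq:third}
\cD_f\,\E^z[G,G]=\E^z\big[[G,G],F_f\big]+2\E^z\big[[G,F_f],G\big].
\end{equation}

\begin{lemma}[Galilean invariance]\label{lem:gal}
For integers $s<s'$ and $v\in\R^2$, we have $\EE\,\E^{s,x}[v\cdot X_{s'},v\cdot X_{s'}]=(s'-s)\,v\cdot Qv$.
\end{lemma}
\begin{proof}
Add $\eps v\cdot y$ to $h(s'-,y)$ and solve backward. The function
\[
h\big(t,y+\eps(s'-t)Qv\big)+\eps v\cdot y+\tfrac12\eps^2(s'-t)\,v\cdot Qv
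\]
solves the same problem with translated kicks. These have the same law as the original ones and are independent of $h(s'-)$. Take expectations at time $s$, note that $\EE h(s,\cdot)$ is constant, and differentiate twice in $\eps$.
\end{proof}

\subsection{Tools}
We use three standard facts.

\emph{Gaussian calculus} \cite{NP12}. Let $\omega_\theta=\theta\omega+\sqrt{1-\theta^2}\,\omega'$, with $\omega'$ an independent copy. For Malliavin differentiable $Y,Y'$ with square integrable gradients,
\begin{equation}\label{eq:cov}
\Cov(Y,Y')=\beta^2\int_0^1\EE\langle\cD Y(\omega),\cD Y'(\omega_\vartheta)\rangle\dd\vartheta,\qquad \Var Y\le\beta^2\EE\|\cD Y\|^2 .
\end{equation}
The same formula with $\int_0^\theta$ gives $\Cov(Y(\omega),Y'(\omega_\theta))$.

\emph{Isoperimetry} \cite{B75}. If $\PP(S)\ge e^{-r^2/2}$, then $S+\{f:\|f\|\le\beta r\}$ has inner probability at least $1/2$.

\emph{BMO martingales} \cite[Chapters 2 and 3]{K94}. Let $M$ be a continuous martingale with $M_0=0$ and $\E[\langle M\rangle_\infty-\langle M\rangle_\tau\,|\,\cF_\tau]\le B$ for all stopping times $\tau$. Then $\|M_\infty\|_{L^p}\le C_p\sqrt B$ for all $p<\infty$. If $B$ is below an absolute constant, then $\E e^{|M_\infty|}\le2$. For every $B$, the stochastic exponential of $M$ has $L^p$ norm at most $C_B$, for some $p>1$ depending only on $B$.

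\subsection{The steps}
\begin{definition}\label{def:reg}
Let $\cA_n(K)$ be the set of environments with $\max_k\|\nabla V_k\|_\infty\le K$ for which the following hold, for all integers $s\ge n$ and $1\le T\le N-s$, and all $|x-x'|\le\sqrt T$:
\begin{itemize}
\item[(R1)] $\E^{s,x}|X_{s+T}-x|\le K\sqrt T$;
\item[(R2)] $d_{TV}(\P^{s,x}_{s+T},\P^{s,x'}_{s+T})\le1-1/K$;
\item[(R3)] $\|\rho^{s,x}\one_{(s+T/2,s+T]}\|\le K$.
\end{itemize}
We call these environments \emph{regular}.
\end{definition}

We always have $\|\rho_k^z\|_2\le\|j\|_2$ and $\|\nabla h\|_\infty\le N\max_k\|\nabla V_k\|_\infty$. Hence every quantity whose expectation we take below is bounded by a fixed power of $N(1+\max_k\|\nabla V_k\|_\infty)$. We fix $A=A(\kappa)$ so large that an event of probability $N^{-A}$ contributes $O(1/N)$ to all these expectations, and we ignore such events without further comment.

We argue by backward induction on $n$, with the hypothesis
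\begin{equation}\label{eq:H}
\PP\big(\omega\notin\cA_{n+1}(K)\big)\le N^{-A}.
\end{equation}
\begin{itemize}
\item[\textbf{(S1)}] Regular environments satisfy scale invariant estimates, which survive shifts of bounded norm (Section~\ref{sec:reg}).
\item[\textbf{(S2)}] Under \eqref{eq:H}, the diffusion homogenizes at every scale (Section~\ref{sec:hom}).
\item[\textbf{(K)}] Under \eqref{eq:H}, the homogenized parameters follow \eqref{eq:wolf} and \eqref{eq:cflow}. This is the key step (Section~\ref{sec:key}).
\item[\textbf{(S3)}] These parameters do not depend on $K$. This yields (R1)--(R3) at time $n$ with a constant independent of $K$, which closes the induction (Section~\ref{sec:close}).
\end{itemize}

\section{Proof of step (S1)}\label{sec:reg}

In this section $\omega\in\cA_{n+1}(K)$, and $z=(s,x)$ is any point with real $s\in[n,N]$. The constants $C<\infty$ and $\alpha\in(0,\frac14]$ depend only on $K,Q,j$, and may change from line to line. The \emph{layers} after $s$ are $J_0^s=(s,s+1]$ and $J^s_i=(s+2^{i-1},s+2^i]$ for $i\ge1$.

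\begin{lemma}\label{lem:kernel}
For $0<T\le N-s$, $r\ge0$, $i\ge0$ and $1\le\ell\le d$:
\begin{itemize}
\item[(i)] $\P^z(\sup_{t\le T}|X_{s+t}-x|\ge r\sqrt T)\le Ce^{-\alpha r}$;
\item[(ii)] $d_{TV}(\P^{s,x}_{s+T},\P^{s,x'}_{s+T})\le C\big((1+|x-x'|)^2/T\big)^\alpha$;
\item[(iii)] $\|\rho^z\one_{J_i^s}\one_{\{|y-x|\ge r2^{i/2}\}}\|\le Ce^{-\alpha r}$;
\item[(iv)] $\|\rho^z\one_{(s+d,s+d+\ell]}\|\le C(\ell/d)^\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Between kicks, $\nabla h(t,X_t)$ is a martingale. Hence for integers $k<N$,
\begin{equation}\label{eq:drift}
Q\nabla h(k,x)=\E^{k,x}[X_{k+1}-x].
\end{equation}
By (R1) and the bound on the kicks, the drift is therefore at most $K+qK$ on $[n,N]$. Using the Markov property at the next integer time, we obtain (R1), with a new constant, and the case $r=0$ of (iii), for all real $s\ge n$.

(i) Let $\tau$ be the exit time from the ball of radius $r\sqrt T$. Apply (R1) from the times $s$ and $\tau$. This gives $\P^z(\tau\le s+T)\le1/2$ when $r$ is a large constant. Now iterate.

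(ii) Run both particles to the next integer time, and then make successive attempts to couple them. Let $\sigma=1+|X-X'|+\sqrt{\text{elapsed time}}$ at the start of an attempt. The attempt lasts $\lceil\sigma^2\rceil$ and uses the maximal coupling of the endpoints. By (R2) it fails with probability at most $1-1/K$. By (R1), the next value $\sigma'$ satisfies $\E[\sigma'/\sigma]\le C$. So for small $\alpha$,
\[
\E[(\sigma'/\sigma)^{2\alpha};\text{ failure}]\le(1-1/K)^{1/2}C^{2\alpha}\le1 .
\]
Thus $\sigma^{2\alpha}\one_{\{\text{not coupled}\}}$ is a supermartingale. If the particles are not coupled by time $s+T$, then $\sigma^2$ has reached $T/3$ before coupling. The maximal inequality gives (ii).

(iii) Let $\phi(r,T)=\sup_z\|\rho^z\one_{(s,s+T]}\one_{\{|y-x|\ge r\}}\|$. By the case $r=0$, $\phi(r,T)\le\phi(r,T/4)+C$. If $r$ is large compared with the support of $j$, the strong Markov property at distance $r/2$ gives
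\begin{equation}\label{eq:phi}
\phi(r,T)\le Ce^{-\alpha r/\sqrt T}\phi(r/2,T).
\end{equation}
For a small constant $\eps$ we deduce $\phi(r,\eps r^2)\le\frac12\phi(r/2,\eps r^2/4)+C$. The left side is bounded for bounded $r$, hence for all $r$. So $\phi(\sqrt T,T)\le C$, and \eqref{eq:phi} gives (iii).

By Schur's test, (iii) implies that for every measure $\pi$,
\begin{equation}\label{eq:schur}
\Big\|\int\pi(\mathrm dx)\,\rho^{s,x}\one_{J^s_i}\Big\|^2\le C\sum_B\pi(B)^2,
\end{equation}
where $B$ runs over a partition of $\T$ into squares of side comparable to $2^{i/2}$.

(iv) For integers $b\le N$ and $\ell\le(b-s)/2$, put $\mu(\ell)=\|\rho^z\one_{(b-\ell,b]}\|^2$. Let $\pi=\P^z_{b-2\ell}$, and use squares of side $\sqrt\ell$. By \eqref{eq:schur}, $\mu(\ell)\le C\sum_B\pi(B)^2$.

By (i), at each of the $\ell$ times $k\in(b-2\ell,b-\ell]$, the density $\rho^z_k$ gives mass at least $\pi(B)/2$ to the $C\sqrt\ell$-neighborhood of $B$. By Cauchy--Schwarz, $\mu(2\ell)-\mu(\ell)\ge C^{-1}\sum_B\pi(B)^2$.

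Hence $\mu(\ell)\le\frac{C^2}{1+C^2}\mu(2\ell)$. Iterate until $\ell$ is of order $b-s$, where $\mu\le C$.
\end{proof}

Note that (ii) and (iii) give
\begin{equation}\label{eq:holder}
\|(\rho^{s,x}-\rho^{s,x'})\one_{J^s_l}\|\le C\big((1+|x-x'|)^2\,2^{-l}\big)^\alpha .
\end{equation}

An \emph{observable at $(z,T)$}, for $T\ge1$, is a functional of one of two types:
\begin{itemize}
\item $G=g(X_{s+T})$, with $g$ measurable and $|g(y)|\le1+|y-x|^2/T$;
\item $G=F_e$, with $\|e\|\le1$ and $e$ supported in the time interval $(s+T/4,s+T]$.
\end{itemize}

\begin{lemma}\label{lem:F}
\begin{itemize}
\item[(i)] $\|F_f-\E^zF_f\|_{L^p(\P^z)}\le C_p\|f\|$ for all $p<\infty$.
\item[(ii)] An observable at $(z,T)$ satisfies $\|(\cD\E^zG)\one_{J^s_i}\|\le C2^{-\alpha|i-\log_2T|}$. If $G=F_e$ and the support of $e$ is at spatial distance $r\sqrt T$ from $x$, the bound gains a factor $e^{-\alpha r}$.
\item[(iii)] For every $R<\infty$, $\Phi(R):=\sup_z\sup_{\|f\|\le R}\log\E^ze^{F_f-\E^zF_f}$ is bounded by a constant depending only on $R,K,Q,j$.
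\end{itemize}
\end{lemma}

\begin{proof}
(i) First let $f$ be supported in $J^s_l$. Put $a_k=(j*|f_k|)(X_k)$, so $a_k\le C\|f_k\|_2$. For $i\le l$,
\[
\sum_{k'\in J^k_i}\E^z[a_{k'}|\cF_k]\le C\|f\one_{(k,k+2^i]}\| .
\]
Cut $J^s_l$ into blocks $I$ of length $2^i$. By Lemma~\ref{lem:kernel}(iv), $\E^z\sum_{k\in I}a_k\le C2^{-\alpha(l-i)}\|f\one_I\|$. Summing over the blocks with Cauchy--Schwarz,
\begin{equation}\label{eq:lags}
\sum_k\sum_{k'\in J_i^k}\E^z[a_ka_{k'}]\le C2^{-\alpha(l-i)}\|f\|^2 .
\end{equation}
The diagonal terms obey the bound for $i=0$. So $\E^zF_f^2\le C\|f\|^2$. Together with \eqref{eq:holder} and Lemma~\ref{lem:kernel}(i), this gives
\begin{equation}\label{eq:damp}
\sd\big(\E^z[F_f|\cF_{s+2^i}]\big)\le C2^{-\alpha(l-i)}\|f\|,\qquad i\le l .
\end{equation}

For general $f$, the contributions of the layers $i$ and $l$ thus have covariance at most $C2^{-\alpha|i-l|}\|f\one_{J^s_i}\|\|f\one_{J^s_l}\|$. Hence $\sd(F_f)\le C\|f\|$ from every starting point. This is a BMO bound for the martingale $\E^z[F_f|\cF_t]$, and (i) follows.

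(ii) For $2^i\le T$ we have $\sd(\E^z[G|\cF_{s+2^i}])\le C(2^i/T)^\alpha$. This follows from \eqref{eq:damp} for $G=F_e$, and from Lemma~\ref{lem:kernel}(i)--(ii) for $G=g(X_{s+T})$. If $f$ is supported in $J^s_i$, then $\E^z[G,F_f]$ is unchanged when both variables are conditioned on $\cF_{s+(2^i\wedge T)}$. The first bound follows from \eqref{eq:calc} and \eqref{eq:damp}.

If $e$ is supported far from $x$, then $\|F_e\|_{L^2}\le\|F_e\|_{L^4}\P^z(F_e\ne0)^{1/4}\le Ce^{-\alpha r}$. Take the geometric mean of the two resulting bounds.

(iii) By the BMO bound, $\Phi(R)\le\log2$ for small $R$. For general $R$, choose an integer $b>s$ such that the parts $f^-$ and $f^+$ of $f$ in $(s,b)$ and $(b,N]$ have norm at most $R/\sqrt2$. The term $k=b$ of $F_f$ is at most $CR$ in absolute value. Let $U=u_{f^+}(b,X_b)$. Condition on $\cF_b$, and then use H\"older's inequality with exponents $5/4$ and $5$:
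\[
\log\E^ze^{F_f-\E^zF_f}\le CR+\Phi(R/\sqrt2)+\tfrac45\Phi\big(\tfrac{5R}{4\sqrt2}\big)+\tfrac15\log\E^ze^{5(U-\E^zU)} .
\]
Since $5/(4\sqrt2)<1$, it suffices to bound the last term by a function of $R$.

Let $T=b-s$, and write $U=\sum_lU_l$ according to the layers after $b$. By \eqref{eq:holder}, the sum over $2^l>T$ differs from a constant by at most $CR\big((1+|X_b-x|)^2/(T\vee1)\big)^{\alpha}$. This has all exponential moments, because $2\alpha<1$.

For $2^l\le T$ we have $|U_l|\le C\|f\one_{J^b_l}\|$ and $\E^z|U_l|\le CR(2^l/T)^\alpha$. For any integer $p\ge1$, the last $p$ of these layers contribute at most $CR\sqrt p$. The others contribute more than $1$ with probability at most $CR2^{-\alpha p}$. So the sum over $2^l\le T$ has Gaussian tails.
\end{proof}

\begin{remark}\label{rem:bm}
The two lemmas use only (R1)--(R3) and the boundedness of the drift. So they also hold for Brownian motion with covariance $\nu(u)$, with constants independent of $K$ and $u$. Passing to the limit in Riemann sums, Lemma~\ref{lem:F}(i) and (iii) then hold for $\int g(t,X_t)\dd t$, with $\|g\|_{L^2}$ in place of $\|f\|$.
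\end{remark}

\begin{lemma}[Shifts]\label{lem:shift}
Let primes refer to the environment $\omega+f$. Suppose that
\[
\sup_z\E^z\cosh\big(2q(F_f-\E^zF_f)\big)\le B .
\]
Then there are $p_B,C_B<\infty$, depending only on $B$, such that
\begin{equation}\label{eq:transfer}
\E'^{z}|G|\le C_B\|G\|_{L^{p_B}(\P^z)}\qquad\text{for all }G.
\end{equation}
Moreover, $d_{TV}(\P^{s,x}_t,\P^{s,x'}_t)\le1-\eta$ implies $d_{TV}(\P'^{s,x}_t,\P'^{s,x'}_t)\le1-\eta'$, where $\eta'>0$ depends only on $\eta$ and $B$.

In particular, if $\|f\|\le R$, then $\omega+f\in\cA_{n+1}(K')$ for some $K'$ depending only on $K,R,Q,j$.
\end{lemma}

\begin{proof}
Let $w=h'-h$ and $Y_t=w(t,X_t)+\sum_{s<k\le t}(j*f_k)(X_k)-\E^zF_f$. Under $\P^z$, the process $Y$ is continuous, $Y_N=F_f-\E^zF_f$, and
\[
\mathrm dY=\nabla w\cdot\mathrm dW-\tfrac12\nabla w\cdot Q\nabla w\dd t .
\]
By It\^o's formula, the drift of $\cosh(2qY)$ is at least $q^2|\nabla w|^2$. Hence $\E^z\int|Q\nabla w|^2\dd t\le B$ for every $z$. The density $\mathcal E=\mathrm d\P'^z/\mathrm d\P^z$ is the stochastic exponential of $\int Q\nabla w\cdot\mathrm dW$. So \eqref{eq:transfer} follows from the BMO theory and H\"older's inequality.

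We also have $\E^z\log(1/\mathcal E)\le B/2$. By Jensen's inequality, the density ratio $r$ of the marginals at time $t$ satisfies $\E^z\log^+(1/r)\le B+1$. Put $M=4(B+1)/\eta$. From the common part of $\P^{s,x}_t$ and $\P^{s,x'}_t$, remove the two sets where $r\le e^{-M}$. Mass at least $\eta/2$ remains, so we can take $\eta'=e^{-M}\eta/2$.

For the last assertion, Lemma~\ref{lem:F}(iii) bounds $B$. Then (R1) and (R3) follow from \eqref{eq:transfer}, because $\|\rho'^z\one_J\|$ is the supremum of $\E'^zF_e$ over unit vectors $e$ supported in $J$. Finally, $\|\nabla j*f_k\|_\infty\le CR$.
\end{proof}

\section{Proof of step (S2)}\label{sec:hom}

In this section and the next, $K$ is fixed, $N\to\infty$, and \eqref{eq:H} holds for $n=n_N$. A subscript $\theta$ refers to the environment $\omega_\theta$. For an integer interval $J$ after time $s$, let
\[
c^s_J(\theta)=\frac1{|J|}\int_\T\EE\big\langle\rho^{s,y}\one_J,\rho^{s,0}_\theta\one_J\big\rangle\dd y .
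\]
For an integer interval $I=(s,s+2^i]\subset(n,N]$, define the \emph{block parameters}
\[
\nu_I=2^{-i}\,\EE\,\E^{s,0}\big[X_{s+2^i}X_{s+2^i}^{\mathsf T}\big],\qquad c_I(\theta)=c_I^{s-2^i}(\theta).
\]
The second is defined only when $s-2^i\ge n$. By reflection symmetry, displacements are centered under $\EE\,\E^{z}$.

\subsection{Bounded scales}
\begin{lemma}\label{lem:micro}
Let $s=s_N\ge n$. On bounded time intervals, the total variation distance between $\P^{s+t,x}$ and Wiener measure tends to $0$ in probability, locally uniformly in $(t,x)$. In particular, $\nu_I\to\Id$ and $c_I(\theta)\to1$, uniformly in $\theta$ and in $I$ of bounded length.
\end{lemma}
\begin{proof}
By \eqref{eq:drift}, \eqref{eq:cov} and Lemma~\ref{lem:F}(ii), the centered variable $Q\nabla h(k,x)$ has variance $O(\beta^2)$. So does $\nabla V_k(x)$. For $t\in[k-1,k)$, the drift at $(t,x)$ is $\E^{t,x}[Q\nabla(h(k)+V_k)(X_k)]$.

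The drift is bounded, so over a unit time $\P^{t,x}$ has a density with respect to Wiener measure which is bounded in $L^2$. Hence the drift tends to $0$ in $L^2_{\mathrm{loc}}$, in probability, and Girsanov's theorem gives the first claim. Lemma~\ref{lem:kernel} provides the domination needed for the second.
\end{proof}

\subsection{Large scales}
Take integers $s\ge n$ and $T\to\infty$ with $(N-s)/T\to H\in[1,\infty]$. We \emph{blow up}: time is measured from $s$ in units of $T$, and space in units of $\sqrt T$. We identify $f\in\cH$ with the function $Tf_{s+\lceil tT\rceil}(\sqrt Tx)$, $t>0$, extended by zero outside one period and after the last kick. This preserves the norm of the part of $f$ after $s$, and $\rho^z$ remains a probability density at each time.

A \emph{window} is a compact subinterval of $(0,\infty)$. Let
\[
m=\int\rho^{0,x}\dd x .
\]
By Lemma~\ref{lem:kernel}(iii), $\|m\one_{J\times B}\|\le C_J$ for windows $J$ and unit squares $B$. For a sequence of environments we use three notions of convergence.
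\begin{itemize}
\item $f_N\rightharpoonup\bar f$ means that $\|f_N\|$ is bounded and $\langle m\phi,f_N\rangle\to\int\phi\bar f$ for all $\phi\in C_c((0,\infty)\times\R^2)$.
\item $\Psi_N\Rightarrow\bar\Psi$ means that $\|\Psi_N\|$ is bounded and that, along any subsequence, $f_N\rightharpoonup\bar f$ implies $\langle\Psi_N,f_N\rangle\to\int\bar\Psi\bar f$.
\item For functionals of the path, $G_N\to\bar G$ means the following. For each $\eps>0$ there is a bounded continuous functional $G'$ with $\limsup\|G_N-G'\|_{L^2}\le\eps$, and with $\|\bar G-G'\|_{L^2}\le\eps$ under the limit law.
\end{itemize}

\begin{proposition}\label{prop:hom}
Suppose that the block parameters with $|I|\le T$ are bounded, and that these $\nu_I$ are uniformly positive definite. Consider finitely many jointly Gaussian copies of $\omega$, with scalar correlations in $[0,1]$ that may depend on $N$.

Along a subsequence, there are bounded functions $\bar\nu_t$ and $\bar c_t(\theta)$ of $t\in(0,H)$, and events of probability tending to one, such that the following holds. It holds for every sequence of environments in these events, in each copy, and for every sequence $z_N\to z$.
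\begin{itemize}
\item[(a)] $\P^{z_N}$ converges weakly to the law $\bar\P^z$ of the Gaussian process started from $z$ with centered independent increments of covariance $\Sigma_{t,t'}=\int_t^{t'}\bar\nu$. We write $\bar p^z$ for its density.
\item[(b)] For two copies with correlation $\theta$, $mm_\theta\to\bar c_t(\theta)\dd t\dd x$ vaguely. The limits of $\nu_I$ and $c_I(\theta)$ are the averages of $\bar\nu$ and $\bar c(\theta)$ over the limiting interval.
\item[(c)] $\rho^{z_N}\one_J\Rightarrow\bar p^z\one_J$ for every window $J$ strictly after the time of $z$.
\item[(d)] If $f_N\rightharpoonup\bar f$ and the $f_N$ are supported in such a window, then $F_{f_N}\to\bar F_{\bar f}:=\int\bar f(t,X_t)\dd t$.
\item[(e)] If $G_N\to\bar G$ and $G'_N\to\bar G'$, then $\E^{z_N}[G_N,G'_N]\to\bar\E^z\int\bar Z\cdot Q\bar Z'\dd t$. Here $\bar G=\bar\E^z\bar G+\int\bar Z\cdot\mathrm dX$, and similarly for $\bar G'$.
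\end{itemize}
\end{proposition}

We call such sequences of environments \emph{typical}.

\begin{proof}
The events are obtained by a diagonal argument from countably many convergences in probability, which we now establish.

(a) For $0\le t<t'<H$ and $k,v\in\R^2$, consider
\[
\E^{t,x}e^{ik\cdot(X_{t'}-x)}\qquad\text{and}\qquad\E^{t,x}[v\cdot X_{t'},v\cdot X_{t'}].
\]
Their expectations do not depend on $x$. Their variances are $O(\beta^2)$, by \eqref{eq:cov}, Lemma~\ref{lem:F} and, for the second, \eqref{eq:third} and the Burkholder--Davis--Gundy inequality.

Both are asymptotically equicontinuous in $x$. For the first this is Lemma~\ref{lem:kernel}(ii). For the second, the part of the bracket before time $t+\delta$ has expectation $O(\delta^\alpha)$ in absolute value. The rest is the expectation of a bounded function of $X_{t+\delta}$, to which Lemma~\ref{lem:kernel}(ii) applies.

So along a subsequence, for rational parameters, both converge in probability to constants, locally uniformly in $x$. By Lemma~\ref{lem:gal},
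\begin{equation}\label{eq:Qlimit}
\E^{t,x}[v\cdot X_{t'},v\cdot X_{t'}]\longrightarrow(t'-t)\,v\cdot Qv .
\end{equation}
Lemma~\ref{lem:kernel}(i) gives tightness. By the Markov property, the limit process is continuous with independent increments, hence Gaussian. It is centered by symmetry, and its covariances are the limits of the annealed ones.

(b), (c) We first prove that
\begin{equation}\label{eq:llt}
\|(\rho^{z_N}-m\bar p^z)\one_J\|\to0 .
\end{equation}
Cut $J$ into intervals $I=(t,t+\delta]$, and let $\mathsf r(x)=\rho^{t-\delta,x}\one_I$. Then $\rho^{z_N}\one_I$ and $m\one_I$ are the integrals of $\mathsf r$ against $\P^{z_N}_{t-\delta}$ and $\int\P^{0,x}_{t-\delta}\dd x$. By (a), these measures converge to $\bar p^z_{t-\delta}(x)\dd x$ and $\mathrm dx$. The map $\mathsf r$ is bounded, exponentially localized and, by \eqref{eq:holder}, asymptotically equicontinuous. So up to $o(1)$ in norm, the difference in \eqref{eq:llt} is given at $(t',y)\in I\times\R^2$ by
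\[
\int\big(\bar p^z_{t-\delta}(x)-\bar p^z_{t'}(y)\big)\,\mathsf r(x)(t',y)\dd x .
\]
The first factor is at most $C(\sqrt\delta+|x-y|)(e^{-|x|}+e^{-|y|})$. As in \eqref{eq:schur}, the squared norm is then at most $C\sum_B(\delta^{3/2}e^{-|x_B|})^2\le C\delta^2$, where $x_B$ is the center of $B$. Summing over $I$ gives $C\delta$, which proves \eqref{eq:llt}.

Next, $\int\phi\,mm_\theta=\int\E^{0,x}F_e\dd x$ with $e=\phi m_\theta$. By Lemma~\ref{lem:F}(ii), its gradient in either copy is bounded, so its variance is $O(\beta^2)$. Its mean is the integral of $\phi$ against $\EE[mm_\theta]$, which does not depend on $x$ and converges vaguely along a subsequence. Now integrate \eqref{eq:llt} over the starting points at the time used to define $c_I$. This shows that the average of the limit over $I$ is $\lim c_I(\theta)$. Hence the limit has a bounded density, which proves (b). Together with \eqref{eq:llt}, this gives (c).

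(d) By (a), the discretization of a continuous compactly supported $g$ converges to $g$ in the sense of $\rightharpoonup$. By linearity and density, it thus suffices to show that $\limsup\E^{z_N}F_{f_N}^2\le C\|\bar f\|^2_{L^2}$.

Expand the square. By \eqref{eq:lags}, pairs of times at distance at most $\delta$ contribute $O(\delta^\alpha)$. The other pairs give twice $\sum_k\E^{z_N}[(j*f_{N,k})(X_k)\,u^\delta_N(k,X_k)]$, where
\[
u_N^\delta(t,x)=\langle\rho^{t,x}\one_{(t+\delta,\infty)},f_N\rangle .
\]
By (c), $u_N^\delta$ converges boundedly and locally uniformly to the corresponding function $\bar u^\delta$. By (c) again, the sum converges to $\int\bar p^z\bar f\,\bar u^\delta$. This is at most $C\|\bar f\|_{L^2}^2$ uniformly in $\delta$, because $\|\bar p^{t,x}_{t'}\|_2\le C(t'-t)^{-1/2}$ and the window is bounded.

(e) The expected bracket is continuous in $L^2$. So we may replace $G_N$ by $\sum_ia_i\cdot\Delta_i$, and $G'_N$ by $\sum_ia'_i\cdot\Delta_i$. Here $\Delta_i=X_{t_{i+1}}-X_{t_i}$, and $a_i,a'_i$ are bounded, continuous and $\cF_{t_i}$-measurable. By (a), $\E[\Delta_i|\cF_{t_i}]\to0$ in $L^2$, so we may also center $\Delta_i$ given $\cF_{t_i}$. The integrand $Z$ of the $i$th term is then supported in $[t_i,t_{i+1}]$. By \eqref{eq:Qlimit}, the expected bracket converges to $\sum_i(t_{i+1}-t_i)\bar\E^z[a_i\cdot Qa'_i]$.
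\end{proof}

We record three consequences.

\emph{Compactness.} By (b), every bounded sequence $f_N$ has a subsequence with $f_N\rightharpoonup\bar f$, and $\|\bar f\|_{L^2}^2\le\sup_t\bar c_t(1)\limsup\|f_N\|^2$.

\emph{Products.} Suppose that $\Psi_N\Rightarrow\bar\Psi$ in the copy $\omega$ and $\Psi'_N\Rightarrow\bar\Psi'$ in the copy $\omega_\theta$. By (b), $m\phi\rightharpoonup\bar c(\theta)\phi$ in $\omega_\theta$. Testing $\Psi'_N$ against this sequence gives
\begin{equation}\label{eq:product}
\Psi'_N\rightharpoonup\bar c(\theta)\bar\Psi'\ \text{ in }\omega,\qquad\text{hence}\qquad\langle\Psi_N,\Psi'_N\rangle\to\int\bar c_t(\theta)\,\bar\Psi\,\bar\Psi' .
\end{equation}

\emph{Gradients.} Let $G_N\to\bar G$ be observables at a macroscopic scale. By (d), (e) and Lemma~\ref{lem:F}(ii),
\begin{equation}\label{eq:grad}
\cD\,\E^{z_N}G_N\Rightarrow\bar\Psi .
\end{equation}
Here $\int\bar\Psi\bar f$ is the first variation of $\bar\E^z\bar G$ when the drift $Q\nabla\bar u_{\bar f}$ is added to the limit process, with $\bar u_{\bar f}(z)=\int\bar p^z\bar f$.

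\section{Proof of the key step}\label{sec:key}

\begin{proposition}\label{prop:key}
Under \eqref{eq:H}, uniformly in $I$ and $\theta$,
\[
\nu_I-\nu(u)\to0,\qquad c_I(\theta)-c(u,\theta)\to0,\qquad\text{where } u=\log|I|/\log N .
\]
\end{proposition}

Let $I_1,I_2$ be the two halves of $I$. Define $\Delta_I=(\Delta^\nu_I,\Delta^c_I(\theta))$ by
\begin{equation}\label{eq:rec}
\nu_I=\tfrac12(\nu_{I_1}+\nu_{I_2})+\beta^2\Delta^\nu_I,\qquad c_I=\tfrac12(c_{I_1}+c_{I_2})+\beta^2\Delta^c_I .
\end{equation}
We will show that $\Delta_I$ is bounded. We will also compute its limit in a blow-up with $T=|I|/2\to\infty$ and $H=\infty$, under the hypothesis of Proposition~\ref{prop:hom}.

The function $\vartheta\mapsto\EE[mm_\vartheta]$ is nondecreasing. So by Helly's theorem, one subsequence gives $\bar c(\vartheta)$ for all fixed $\vartheta$. When $\theta$ depends on $N$, we also extract the limit for that sequence of correlations.

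The limits are expressed through a Gaussian model. Put $\bar D_t(\theta)=\int_0^\theta\bar c_t(\vartheta)\dd\vartheta$. Let $\Xi,\Xi_\theta$ be white noises, each of intensity $\bar D_t(1)$, with cross intensity $\bar D_t(\theta)$. We write $\delta$ for first variations under the drifts $Q\nabla\bar u_\Xi$ and $Q\nabla\bar u_{\Xi_\theta}$. The cross spectral density of $\bar u_\Xi(t)$ and $\bar u_{\Xi_\theta}(t')$ is
\[
S_\theta(k;t,t')=\int_{t\vee t'}^\infty\bar D_r(\theta)\,e^{-\frac12k\cdot(\Sigma_{t,r}+\Sigma_{t',r})k}\dd r .
\]
For constant coefficients, it equals $\bar D(\theta)e^{-\frac12|t-t'|k\cdot\bar\nu k}/(k\cdot\bar\nu k)$.

\subsection{The covariance of two consecutive legs}
Let $P=\P^{s',y}_s$ with $s'<s$. Let $\psi(x)$ be a random function that depends only on the kicks after $s$. Apply \eqref{eq:cov} and \eqref{eq:calc}, and sum over an orthonormal basis of $\cH$:
\begin{equation}\label{eq:legs}
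\EE[P\psi]-(\EE P)(\EE\psi)=\beta^2\int_0^1\EE\,\cT\big(\cD\psi(\omega_\vartheta)\big)\dd\vartheta,\qquad
\cT(\Psi)=\E^{s',y}\big[\Psi(X_s),\rho^{s,X_s}\big].
\end{equation}
Here the bracket of two $\cH$-valued variables is the sum of the brackets of their coordinates. Layer by layer, Cauchy--Schwarz and Lemma~\ref{lem:kernel}(iii) give
\begin{equation}\label{eq:trace}
|\cT(\Psi)|\le C\sum_i\Big(\E^{s',y}\|\Psi(X_s)\one_{J^s_i}\|^2\Big)^{1/2}.
\end{equation}

In our applications, $\Psi(x)$ is the gradient of the expectation of an observable, multiplied by at most a polynomial in the rescaled position. By Lemma~\ref{lem:F}(ii), the series \eqref{eq:trace} is bounded, and only boundedly many layers matter in the limit.

For such a layer $J$, \eqref{eq:holder} lets us replace $\rho^{s,x}\one_J$ by a finite sum $\sum_B\chi_B(x)\rho^{s,x_B}\one_J$ with continuous $\chi_B$. The error is arbitrarily small in $L^2(P)$. The contribution of $J$ becomes
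\[
\sum_B\E^{s',y}\big[\langle\Psi(X_s),\rho^{s,x_B}\one_J\rangle,\ \chi_B(X_s)\big].
\]
The inner products converge locally uniformly in the position, by \eqref{eq:product} and \eqref{eq:grad}, and they carry the weight $\bar c(\vartheta)$. Proposition~\ref{prop:hom}(e) then applies. Integrating in $\vartheta$, we conclude that
\begin{equation}\label{eq:legslimit}
\beta^{-2}\big(\EE[P\psi]-(\EE P)(\EE\psi)\big)\longrightarrow\EE\big[\delta\bar P\,(\delta\bar\psi)\big].
\end{equation}

\subsection{The diffusivity}
In rescaled units let $I=(0,2]$, $P=\P_1^{0,0}$ and $\psi(x)=\E^{1,x}(v\cdot X_2)^2$. Then $\EE\psi(x)=(v\cdot x)^2+v\cdot\nu_{I_2}v$. So the left side of \eqref{eq:legs} equals $2\beta^2v\cdot\Delta_I^\nu v$, and $\Delta_I^\nu$ is bounded.

Write $b=Q\nabla\bar u_\Xi$, and let $\bar P_{t,t'}$ be the limiting semigroup. The right side of \eqref{eq:legslimit} is
\[
\int_0^1\mathrm dt\int_1^2\mathrm dt'\ \EE\,\bar\E^{0,0}\Big[b(t,X_t)\cdot\nabla\bar P_{t,t'}\big(2(v\cdot b(t',\cdot))(v\cdot\,\cdot)\big)(X_t)\Big].
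\]
With $\Sigma=\Sigma_{t,t'}$, the operator $\bar P_{t,t'}$ maps $e^{ik\cdot x}v\cdot x$ to $e^{ik\cdot x-\frac12k\cdot\Sigma k}(v\cdot x+iv\cdot\Sigma k)$. Since $X_t$ is centered, $v\cdot\Delta^\nu_Iv$ converges to
\begin{equation}\label{eq:nuF}
\int_0^1\!\mathrm dt\int_1^2\!\mathrm dt'\int\frac{\mathrm dk}{(2\pi)^2}\,S_1(k;t,t')\,e^{-\frac12k\cdot\Sigma k}\,(v\cdot Qk)\big\{v\cdot Qk-(k\cdot Qk)(v\cdot\Sigma k)\big\}.
\end{equation}

We evaluate this at the constant coefficients $\nu(u)$ and $c(u,\cdot)$. Substitute $k=\nu^{-1/2}k'$ and use polar coordinates. Each of the two radial integrals equals $1/(2(t'-t))$, and $\int_0^1\int_1^2\mathrm dt'\mathrm dt/(t'-t)=2\log2$. For $v$ the first basis vector, the angular average is
\[
\big\langle\lambda_1^2\cos^2-\lambda_1\cos^2(\lambda_1\cos^2+\lambda_2\sin^2)\big\rangle=\tfrac18\lambda_1(\lambda_1-\lambda_2).
\]
The off-diagonal entries vanish by symmetry. By \eqref{eq:wolf}, the value of \eqref{eq:nuF} is therefore $\frac{\log2}{4\pi\hb^2}\,v\cdot\dot\nu(u)v$.

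\subsection{The overlap}
In rescaled units let $I=(2,4]$. Then $\beta^2\Delta^c_I$ is the average of $c^0_J-c^s_J$ over the two choices $(s,J)=(1,(2,3])$ and $(s,J)=(2,(3,4])$. Fix one of them, and put
\[
O(x,x')=\langle\rho^{s,x}\one_J,\rho_\theta^{s,x'}\one_J\rangle,\qquad \Pi^y=\P^{0,y}_s\otimes(\P_\theta)^{0,0}_s .
\]
By the Markov property, $|J|c_J^0=\int\EE[\Pi^yO]\dd y$. The annealed one-particle kernel is a convolution, so $|J|c_J^s=\int(\EE\P^{0,y}_s\otimes\EE\P^{0,0}_s)(\EE O)\dd y$. Hence
\[
|J|(c^0_J-c^s_J)=\int(E_1(y)+E_2(y))\dd y,
\]
where
\[
E_1(y)=\EE[\Pi^yO]-(\EE\Pi^y)(\EE O),\qquad E_2(y)=\big(\EE\Pi^y-\EE\P^{0,y}_s\otimes\EE\P^{0,0}_s\big)(\EE O).
\]
There are two particles, each with a first leg before $s$ and a second leg after $s$.

\emph{The term $E_1$.} Apply \eqref{eq:cov} to the Gaussian pair $(\omega,\omega_\theta)$. We get four terms of the form \eqref{eq:legs}. In each, one derivative falls on a first leg and the other on a second leg, and the remaining first leg is integrated out. When the two differentiated legs belong to different particles, the correlation $\vartheta$ runs over $[0,\theta]$ rather than $[0,1]$.

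As a function of $\omega$, $O(x,x')=\E^{s,x}F_e$ with $e=\rho_\theta^{s,x'}\one_J$, and symmetrically in $\omega_\theta$. By Lemma~\ref{lem:kernel}(iii) and Lemma~\ref{lem:F}(ii), both gradients of $O$ have norm at most $C2^{-\alpha|i-\log_2T|}e^{-\alpha|x-x'|}$ on the $i$th layer. So \eqref{eq:trace} gives $|E_1(y)|\le C\beta^2e^{-\alpha|y|}$.

By \eqref{eq:product}, $e\rightharpoonup\bar c(\theta)\bar p^{s,x'}\one_J$. Hence each term converges as in \eqref{eq:legslimit}, with $O$ replaced by $\bar O(x,x')=\int_J\int\bar c_r(\theta)\,\bar p_r^{s,x}\bar p_r^{s,x'}$.

\emph{The term $E_2$.} Write $\EE O(x,x')=\EE'\langle\mathsf r(x),\mathsf r'(x')\rangle$. Here $\mathsf r(x)=\rho^{s,x}\one_J$ and $\mathsf r'(x)=\rho_\theta^{s,x}\one_J$ are computed in an independent copy of the pair, with expectation $\EE'$. By \eqref{eq:cov},
\[
E_2(y)=\beta^2\int_0^\theta\EE\,\EE'\big\langle\cD\,\E^{0,y}\mathsf r(X_s),\ (\cD\,\E^{0,0}\mathsf r'(X_s))(\omega_\vartheta)\big\rangle_{\cH\otimes\cH}\dd\vartheta .
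\]
By \eqref{eq:calc} and Lemma~\ref{lem:F}(i), applied to each coordinate,
\[
\|\cD\,\E^{0,y}\mathsf r(X_s)\|^2\le C\,\E^{0,y}\|\mathsf r(X_s)\|^2 .
\]
This also holds after multiplying $\mathsf r$ by a spatial cutoff. Splitting space into the points closer to $y$ and those closer to $0$ gives $|E_2(y)|\le C\beta^2e^{-\alpha|y|}$.

The same inequality lets us replace $\mathsf r$ and $\mathsf r'$ by finite sums $\sum_B\chi_B(x)\mathsf r(x_B)$, as before. Then \eqref{eq:product} and \eqref{eq:grad} give $\beta^{-2}E_2(y)\to\EE[(\delta\bar\P^{0,y}_s\otimes\delta\bar\P^{0,0}_{\theta,s})\bar O]$.

\emph{Integration in $y$.} These bounds show that $\Delta^c_I$ is bounded, and they allow dominated convergence in $y$.

Consider the two terms in which both variations fall on the same particle. By translation invariance, we may integrate over the starting point of the other particle. This replaces its density by $1$. The result is the variation of a total mass, which is zero.

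In the three remaining terms we integrate over both starting points, by translation invariance again. Each variation becomes the variation of a uniform density. A drift $b$ acting at time $t$ changes this density at time $r$ by $-\bar P_{t,r}\nabla\cdot b(t)$. The three terms cover the pairs of times $(t,t')$ that are not both after $s$. Hence $\beta^{-2}(c^0_J-c^s_J)$ converges to
\begin{equation}\label{eq:cF}
\int_J\frac{\mathrm dr}{|J|}\,\bar c_r(\theta)\int\frac{\mathrm dk}{(2\pi)^2}(k\cdot Qk)^2\iint_{[0,r]^2\setminus[s,r]^2}S_\theta(k;t,t')\,e^{-\frac12k\cdot(\Sigma_{t,r}+\Sigma_{t',r})k}\dd t\dd t' .
\end{equation}

For constant coefficients, the innermost double integral is $\frac{\bar D(\theta)}{k\cdot\nu k}\int_{r-s}^r2\tau e^{-\tau k\cdot\nu k}\dd\tau$. The angular average of $(\lambda_1\cos^2+\lambda_2\sin^2)^2$ is $\Lambda$. So the integral in $k$ equals
\[
\frac{\bar D(\theta)\Lambda}{2\pi\sqrt{\det\nu}}\,\log\frac r{r-s}.
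\]
The logarithm averages to $\log2$ over $r\in J$ and the two choices of $(s,J)$. By \eqref{eq:cflow}, the limit of $\Delta_I^c$ at the coefficients $\nu(u),c(u,\cdot)$ is $\frac{\log2}{4\pi\hb^2}\,\partial_uc(u,\theta)$.

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $\eps_i$ be the largest error in the statement over all $\theta$ and all $|I|\le2^i$. Put $u_i=i\log2/\log N$, and
\[
\Delta^*(u)=\tfrac{\log2}{4\pi\hb^2}\big(\dot\nu(u),\partial_uc(u,\cdot)\big).
\]
Fix $\eps_*>0$ so small that $\eps_i\le\eps_*$ forces uniform positive definiteness.

The integrals \eqref{eq:nuF} and \eqref{eq:cF} converge absolutely, and still do when the Gaussian factors are differentiated in $\bar\nu$. So they are Lipschitz functions of $(\bar\nu,\bar c)$ in the supremum norm. By Proposition~\ref{prop:hom}(b), in the blow-up at scale $2^{i-1}$ these coefficients are within $\limsup\eps_{i-1}$ of $\nu(u),c(u,\cdot)$, where $u=\lim u_i$.

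Arguing by contradiction along subsequences, we find $C_*$ such that for each $\eta>0$ there is $M$ with
\[
|\Delta_I-\Delta^*(u_i)|\le C_*\eps_{i-1}+\eta
\]
whenever $N\ge M$, $|I|=2^i\ge M$, $\eps_{i-1}\le\eps_*$, and $I$ is at distance at least $M|I|$ from $N$.

Now iterate \eqref{eq:rec} from an interval of length $2^l$ down to length about $M$, where Lemma~\ref{lem:micro} applies. At level $i$, the fraction of subintervals that are too close to $N$ is at most $1\wedge(M2^{i-l})$. Since $\Delta_I$ is bounded, they contribute $O(\beta^2\log M)=o(1)$ in total. The terms $\beta^2\Delta^*(u_i)$ form a Riemann sum for the increment of $(\nu,c)$.

Hence, as long as $\eps_{l-1}\le\eps_*$,
\[
\eps_l\le o(1)+C\eta+C_*\beta^2\sum_{i<l}\eps_i .
\]
There are $O(\beta^{-2})$ levels and $\eta$ is arbitrary, so Gronwall's lemma concludes the proof.
\end{proof}

From now on, in every blow-up with $\log T/\log N\to u$, we have $\bar\nu_t=\nu(u)$ and $\bar c_t(\theta)=c(u,\theta)$ for $t<H$.

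\section{Proof of step (S3)}\label{sec:close}

\begin{proposition}\label{prop:close}
There is $K$ such that $\PP(\omega\notin\cA_0(K))\le N^{-A}$ for all large $N$.
\end{proposition}

\begin{proof}
Let $A'=A+2\kappa+3$ and $R=1+\hb\sqrt{8\pi A'}$. Let $S(n,T)$ be the event that one of (R1)--(R3) fails for $s=n$, this value of $T$, and some $x\in[0,1]^2$.

\emph{Claim.} There is $K_0\ge1$ with the following property. For each $K\ge2K_0$ and all large $N$, \eqref{eq:H} implies that $\PP(S(n,T))\le N^{-A'}$ for all $T$.

Grant the claim. Take $K\ge2K_0$ so large that $\max_k\|\nabla V_k\|_\infty\le K$ with probability at least $1-N^{-A-2}$. This is possible by Gaussian concentration, because $\beta^2\log(NL)$ is bounded. A union bound over $L^2$ unit squares and $N$ values of $T$ then gives, by backward induction,
\[
\PP(\omega\notin\cA_n(K))\le(N-n+1)N^{-A-2}.
\]
This proves the proposition.

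Suppose that the claim fails along a sequence $(N,n,T)$. By isoperimetry, the $R$-neighborhood of $S(n,T)$ has probability at least $1/2$. So there are typical environments $\omega_N\in\cA_{n+1}(K)$ and shifts $\|f_N\|\le R$ with $\omega_N+f_N\in S(n,T)$. We will reach a contradiction.

Assume first that $T\to\infty$, and blow up from time $n$. Along a subsequence, $f_N\rightharpoonup\bar f$ with $\|\bar f\|_{L^2}\le RD(1)$.

\emph{Step 1: smoothing the shift.} Let $J=[\delta,1/\delta]$. Let $g$ be smooth and compactly supported in $(J\cap(0,H))\times\R^2$, with $\|g\|_{L^2}\le RD(1)$ and with $g$ close to $\bar f\one_J$ in $L^2$. Let $g_N\in\cH$ be its discretization.

By Lemmas~\ref{lem:F}(iii) and~\ref{lem:shift}, all environments on the segment from $\omega_N+g_N$ to $\omega_N+f_N$ lie in one class $\cA_{n+1}(K')$. They also satisfy \eqref{eq:transfer} relative to $\omega_N$. The constants here depend on $K$, but not on $\delta$ or $g$.

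Let $G$ be an observable at scale $T$, started at time $n$ within distance $2\sqrt T$ of the origin. Differentiate its expectation along the segment, using \eqref{eq:calc}. By Lemma~\ref{lem:F}(ii), the part of $f_N$ outside $J$ contributes $O(\delta^\alpha)$. The rest contributes at most
\[
C\,\|F_{f_N\one_J-g_N}\|_{L^p(\P)}
\]
for some $p<\infty$, where $\P$ refers to $\omega_N$. By Proposition~\ref{prop:hom}(d), the $L^2$ norm of this functional is asymptotically at most $C_\delta\|\bar f\one_J-g\|_{L^2}$. Its higher norms are bounded, by Lemma~\ref{lem:F}(i).

Choose first $\delta$ and then $g$, and interpolate. The expectations of $G$ in $\omega_N+f_N$ and in $\omega_N+g_N$ then differ by as little as we wish, uniformly in $G$. The left sides of (R1)--(R3) are suprema of such expectations, or of their differences. So it suffices to prove (R1)--(R3) at $(n,T)$ for $\omega_N+g_N$, with a constant $K_0$ that does not depend on $K$, $\delta$ or $g$.

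\emph{Step 2: the smooth shift.} The functional $F_{g_N}$ is bounded and asymptotic to $\int g(t,X_t)\dd t$. For starting points in a bounded rescaled region, Proposition~\ref{prop:hom}(a) applies. For distant starting points, $F_{g_N}=0$ with probability close to one. So by Remark~\ref{rem:bm},
\[
\limsup_{N\to\infty}\ \sup_z\,\E^z\cosh\big(2q(F_{g_N}-\E^zF_{g_N})\big)\le B_0,
\]
where $B_0$ depends only on $R,Q,\hb,j$. Lemma~\ref{lem:shift} thus applies with $B=B_0+1$. It remains to bound three quantities in the typical environment $\omega_N$, independently of $K$.
\begin{itemize}
\item For (R1): the moments of the rescaled displacement converge to Gaussian moments.
\item For (R3): let $e_N$ be unit vectors supported in the window $[\frac12,1]$. Along a subsequence, $e_N\rightharpoonup\bar e$ with $\|\bar e\|_{L^2}\le D(1)$. By Proposition~\ref{prop:hom}(d) and the boundedness of higher moments, $\|F_{e_N}\|_{L^{p_B}}\to\|\bar F_{\bar e}\|_{L^{p_B}}$. This limit is bounded by Remark~\ref{rem:bm}.
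\item For (R2): for any sets $U_N$, the functions $y\mapsto\P^{1/2,y}(X_1\in U_N)$ are asymptotically equicontinuous, by Lemma~\ref{lem:kernel}(ii). So the total variation distance at time $1$ is asymptotically at most that between two Gaussian laws of covariance $\nu(u)/2$ whose centers are at distance at most $1$.
\end{itemize}
This gives $K_0$, and a contradiction when $T\to\infty$.

\emph{Step 3: bounded $T$.} We do not rescale, and we use Lemma~\ref{lem:micro} in place of Proposition~\ref{prop:hom}. Along a subsequence, each $f_{N,n+k}$ converges weakly in $L^2(\R^2)$ to some $\bar f_k$, with $\sum_k\|\bar f_k\|_2^2\le R^2$. Then $j*f_{N,n+k}$ converges boundedly and locally uniformly.

In Step 1, take $J$ to be the first $\lceil1/\delta\rceil$ kicks after time $n$, and let $g$ be a compactly supported approximation of $\bar f$ on $J$. The later kicks again contribute $O(\delta^\alpha)$, since $T$ is fixed. The functional $F_{f_N\one_J-g}$ is bounded, and it is small with high probability.

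In Step 2, all the quantities converge to their values for standard Brownian motion. By Remark~\ref{rem:bm}, these are bounded independently of $K$ and $T$. Enlarging $K_0$ once, we obtain the same contradiction.
\end{proof}

\section{Proofs of Theorems \ref{th:point} and \ref{th:field}}

By Proposition~\ref{prop:close}, \eqref{eq:H} holds with $n=0$. So Sections~\ref{sec:reg}--\ref{sec:key} apply to all starting times.

We use the following form of Stein's method \cite{NP12}. For a centered $Y$, put
\[
\Gamma_Y=\beta^2\int_0^1\langle\cD Y(\omega),\cD Y(\omega_\theta)\rangle\dd\theta .
\]
By \eqref{eq:cov}, $\EE[Ye^{itY}]=it\,\EE[e^{itY}\Gamma_Y]$ and $\Var Y=\EE\Gamma_Y$. So if $\Gamma_Y\to\sigma^2$ in $L^1$, then $Y$ converges in law to $N(0,\sigma^2)$ and $\Var Y\to\sigma^2$. We apply this to linear combinations.

\begin{proof}[Proof of Theorem~\ref{th:point}]
Let $z=(s,x)$ and $z'=(s',x')$ be two of the points, in reversed time, with $s\ge s'$ and exponent $\zeta$. By \eqref{eq:calc}, we need the limit of $\beta^2\sum_iO_i$, where
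\[
O_i=\langle\rho^z\one_{J^s_i},\rho^{z'}_\theta\rangle .
\]
On regular environments $O_i\le C$. Fix $\eps>0$.

If $2^i\le N^{\zeta-\eps}$, then $O_i\to0$ uniformly. This follows from Lemma~\ref{lem:kernel}(iv) when $s-s'\ge N^{\zeta-\eps/2}$, and from Lemma~\ref{lem:kernel}(iii) otherwise.

If $N^{\zeta+\eps}\le2^i\le N^{1-\eps}$, both points converge to the origin in the blow-up at $z'$ with $T=2^i$. By Propositions~\ref{prop:hom}(c) and~\ref{prop:key}, and by \eqref{eq:product},
\[
O_i-c(u_i,\theta)\,\frac{\log2}{4\pi\sqrt{\det\nu(u_i)}}\longrightarrow0\quad\text{in }L^1 .
\]
This is uniform in $i$, because it holds along every sequence $i=i_N$.

The remaining layers contribute $O(\eps)$ to $\beta^2\sum_iO_i$. Summing over $i$ and integrating in $\theta$, we obtain the $L^1$ limit
\[
\int_\zeta^1\frac{\hb^2D(u)}{\sqrt{\det\nu(u)}}\dd u=\int_\zeta^1\gamma(u)\dd u .\qedhere
\]
\end{proof}

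\begin{proof}[Proof of Theorem~\ref{th:field}]
Blow up from time $0$ with $T=N$. Let $Y$ be the variable associated with $(t,\phi)$. Then $\beta\,\cD Y=\int\phi(x)\rho^{1-t,x}\dd x$.

By \eqref{eq:schur}, the part of this vector in the first $\delta$ units of time has squared norm $O(\delta)$. On the remaining window, Proposition~\ref{prop:hom}(c) applies. Hence
\[
\beta\,\cD Y\Rightarrow\bar\Psi:=\one_{(1-t,1)}\int\phi(x)\,\bar p^{1-t,x}\dd x .
\]
For two such variables, \eqref{eq:product} gives
\[
\beta^2\int_0^1\langle\cD Y(\omega),\cD Y'(\omega_\theta)\rangle\dd\theta\longrightarrow D(1)\int\bar\Psi\,\bar\Psi'\quad\text{in }L^1 .
\]
The right side is the covariance of the corresponding averages of $\mathsf v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose $\hb^2\det Q<1$. Then \eqref{eq:cov} and Lemma~\ref{lem:kernel}(iii) give $\Var h(s,0)\le\beta^2\EE\|\rho^{s,0}\|^2\le C\beta^2\log N$, for all $s$.

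Suppose instead that $\mathsf d=\hb^2\det Q\ge1$, and let $u<1/\mathsf d$. Apply Theorem~\ref{th:point} with $\lfloor N^u\rfloor$ in place of $N$, $\hb^2u$ in place of $\hb^2$, and a larger $\kappa$. It gives
\[
\Var\sh(\lfloor N^u\rfloor,0)\longrightarrow\hb^2\int_0^u\frac{1+\mathsf ar}{1-\mathsf dr}\dd r .
\]
The right side diverges as $u\uparrow1/\mathsf d$.
\end{proof}

\end{document}
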